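\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Hess}{Hess}

\title[Recovery of a Lorentzian metric and of critical potentials]{Recovery of a Lorentzian metric and of critical potentials on spacetimes without null cut points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(\Omega,g)$ be a compact Lorentzian manifold of dimension $1+n\ge3$ bounded by two spacelike Cauchy surfaces. We prove that, in the class of such manifolds without null cut points, the Cauchy data of the equation $\Box_gu=0$ determine $g$ up to an isometry. No lateral measurements are used, and no part of the metric is known in advance. Smooth lower order terms are recovered at the same time, up to the natural gauge. On any compact domain without null cut points in a known globally hyperbolic spacetime, we also determine time-dependent potentials in the scale invariant class $L^{(n+1)/2}$. Both results fail on $[0,T]\times S^n$, $n$ odd, as soon as $T$ exceeds the cut time $\pi$.
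\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem}
Let $(\M,g)$ be a smooth connected globally hyperbolic Lorentzian manifold of dimension $1+n$, $n\ge2$, with signature $(-,+,\dots,+)$. We consider the operators
\begin{equation}\label{P}
P=\Box_g+A+q,\qquad \Box_gu=-|g|^{-1/2}\p_j\big(g^{jk}|g|^{1/2}\p_ku\big),
\end{equation}
where $A$ is a complex vector field and $q$ a complex function. We denote by $I^\pm$ and $J^\pm$ the chronological and causal futures and pasts, and we set $J=J^+\cup J^-$.

By a \emph{domain} we mean a compact set $\Omega\subset\M$ which is the closure of an open set with Lipschitz boundary. A \emph{slab} is a domain $\Omega=J^+(\Sigma_-)\cap J^-(\Sigma_+)$, where $\Sigma_-$ and $\Sigma_+\subset I^+(\Sigma_-)$ are compact smooth spacelike Cauchy surfaces. For a slab with outward unit normal $\nu$, and for smooth coefficients, the Cauchy data set is
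\[
\mathcal C(P)=\{(u|_{\p\Omega},\p_\nu u|_{\p\Omega}):\ u\in C^\infty(\Omega),\ Pu=0\}.
\]
It is the graph of the map sending the initial state of a wave to its final state. Our first problem is to recover $g$, $A$ and $q$ from $\mathcal C(P)$.

In our second problem $g$ is known, $A=0$, $\Omega$ is any domain and $q\in L^{(n+1)/2}(\Omega)$. We set $p=2(n+1)/(n-1)$, so that multiplication by $q$ maps $L^p$ to $L^{p'}$, and we define
\[
\mathcal C_q=\{(\Box_g+q)(1_\Omega u):\ u\in L^p(\Omega),\ (\Box_g+q)u=0\text{ in the interior of }\Omega\}.
\]
The elements of $\mathcal C_q$ are distributions on $\M$ supported on $\p\Omega$. By Green's formula they are the Cauchy data of $u$ in weak form. The problem is to recover $q$ from $\mathcal C_q$.

\subsection{Physical and mathematical motivations}
Kian and Oksanen \cite{KO} determined a bounded potential from the Cauchy data on $[0,T]\times M$, where $M$ is a simple Riemannian manifold. They presented this as a step towards a basic question: do the Cauchy data of the Laplace--Beltrami operator determine a smooth Riemannian or Lorentzian manifold with boundary? The Riemannian case was settled recently in \cite{OAI}, see also \cite{CFKU}. Our first problem is the Lorentzian case, for manifolds with spacelike boundary.

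Physically, a slab is a portion of a spatially closed universe. Such a universe has no exterior from which it could be probed, and no region where the geometry is known beforehand. One can only compare the state of a wave at two moments. For the Schr\"odinger equation on $\R^n$, data of this kind were considered in \cite{CR}.

Rough potentials arise from the linearization of nonlinear equations, as stressed in \cite{KO}. The space $L^{(n+1)/2}$ is the Lebesgue space that is invariant under the scaling of the wave equation. It plays the role that $L^{n/2}$ has in the elliptic problem \cite{DKS}.

\subsection{Previous literature}
The Boundary Control method recovers metrics that are independent of time \cite{BK}, or analytic in time \cite{E}. For general time dependence, geometric optics reduces the recovery of a potential to the light ray transform \cite{SY}. This transform has been inverted under product, stationarity or analyticity assumptions \cite{FIKO,FIO,S}. Certain classes of unbounded potentials in Minkowski space were treated in \cite{HK}.

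Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} recovered smooth potentials from lateral data, for a known metric satisfying curvature bounds. Filippas and Oksanen \cite{FO} recovered potentials under a null cone foliation assumption. The result closest to our first problem is due to Oksanen, Rakesh and Salo \cite{ORS}. They prove that two globally hyperbolic metrics on $\R^{1+n}$ with the same Cauchy data are isometric, provided that both are Minkowskian outside a compact set and one is $C^2$ close to the Minkowski metric. See also \cite{CJLT} for the lateral Dirichlet-to-Neumann map, and \cite{OS} for counterexamples on non-compact domains.

The uniqueness results above rely on a lateral boundary or on a known exterior region. Neither is available on a slab.

\subsection{Main results}
Our geometric assumption is the absence of null cut points.

\begin{defn}
A domain $\Omega\subset\M$ is simple if every null geodesic segment with endpoints in $\Omega$ has no conjugate points and is, up to parametrization, the only causal curve joining its endpoints.
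\end{defn}

The definition involves no symmetry and no curvature bound. If $M$ is a closed Riemannian manifold, the product slab $[0,T]\times M$ is simple exactly when $T$ is less than the injectivity radius. Every slab can be cut into finitely many simple ones. The cylinders $[0,T]\times M$ over simple manifolds considered in \cite{KO} are simple for all $T$, once $M$ is extended to a complete manifold in which geodesics leaving $M$ do not return.

In the next two theorems, $(\Omega_1,g_1)$ and $(\Omega_2,g_2)$ are slabs whose past boundaries and whose future boundaries have been identified by diffeomorphisms.

\begin{thm}\label{t1}
Suppose that $\Omega_1$ and $\Omega_2$ are simple. Then $\mathcal C(\Box_{g_1})=\mathcal C(\Box_{g_2})$ implies that $g_2=\Psi^*g_1$ for a diffeomorphism $\Psi:\Omega_2\to\Omega_1$ equal to the identity on the boundary.
\end{thm}

This follows from a more general statement, in which only one slab has to be simple.

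\begin{thm}\label{t2}
Let $P_j$ be operators of the form \eqref{P} on $(\Omega_j,g_j)$, with smooth coefficients. Suppose that $\Omega_1$ is simple and that
\begin{equation}\label{hor}
\text{some point of $\Sigma_-$ and some point of $\Sigma_+$ are not causally related in $\Omega_2$.}
\end{equation}
If $\mathcal C(P_1)=\mathcal C(P_2)$, then there are a diffeomorphism $\Psi:\Omega_2\to\Omega_1$, a smooth function $\kappa>0$ and a smooth nowhere vanishing function $c$ such that
\begin{equation}\label{gauge}
\Psi^*g_1=\kappa g_2,\qquad P_2(c\,\Psi^*u)=c\kappa\,\Psi^*(P_1u),\quad u\in C^\infty(\Omega_1).
\end{equation}
On the boundary, $\Psi$ is the identity, $c=\kappa=1$ and $\p_\nu c=0$.
\end{thm}

Conversely, these relations imply $\mathcal C(P_1)=\mathcal C(P_2)$. For the second problem we prove the following.

\begin{thm}\label{t3}
Let $\Omega$ be a simple domain and let $q_1,q_2\in L^{(n+1)/2}(\Omega)$. Then $\mathcal C_{q_1}=\mathcal C_{q_2}$ implies that $q_1=q_2$.
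\end{thm}

The geometric hypotheses cannot be removed. Note that $[0,T]\times S^n$ is simple for $T<\pi$.

\begin{prop}\label{sharp}
Let $n$ be odd. For every $T>\pi$, the conclusion of Theorem \ref{t3} fails on the product slab $[0,T]\times S^n$, and that of Theorem \ref{t2} fails for a pair of arbitrarily small perturbations of it. Moreover, Theorem \ref{t2} is false without \eqref{hor}.
\end{prop}

We do not decide what happens for long slabs of other topologies. We also do not recover an unknown metric in the presence of a rough potential.

\subsection{Remarks about the proofs of the main results}
Consider a point just after the first time at which the two operators differ, and a wave for $P_2$ supported in the double light cone of this point. The wave for $P_1$ with the same Cauchy data can leave the cone only in a thin layer. We show that, when there are no null cut points, such a layer is foliated by strongly pseudoconvex hypersurfaces, whatever the curvature. Unique continuation then confines the second wave to the cone. Hence the map between solutions of the two equations is local, and Theorem \ref{t3} follows.

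The use of unique continuation outside a light cone in this problem is due to \cite{AFO1,AFO2}. There the whole exterior of the cone is needed, which is the reason for the curvature bounds.

When the metrics differ, the light rays through a point of $\Omega_2$ correspond to light rays of $\Omega_1$ that may fail to focus. If $\delta$ measures this failure, the argument above gives locality at scale $\delta^{1/4}$. Testing with geometric optics solutions then yields $\delta\le C\delta^2$, so that $\delta=0$. The idea of obtaining a superlinear gain by Taylor expansion against a transfer functional of small support has a precedent in the elliptic works \cite{OAI,CFKU}. The identification of points with evaluation functionals comes from \cite{LLS}.

\subsection{Outline}
Section 2 contains the unique continuation result, and Section 3 the proof of Theorem \ref{t3}. In Section 4 we recover the scattering of light rays and the causal relation between boundary points. Section 5 gives the focusing argument. Theorems \ref{t1} and \ref{t2} are proved in Section 6, and Proposition \ref{sharp} in Section 7.

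\section{Unique continuation outside a light cone}

We measure lengths with an auxiliary Riemannian metric. We let $t$ be a smooth function with timelike gradient, increasing to the future, whose level sets are Cauchy surfaces. Any smooth spacelike Cauchy surface can be taken as $\{t=0\}$, see \cite{BS}.

We use the following consequences of global hyperbolicity \cite[Chapter 14]{ON}. The relation $z\in I^+(x)$ is open and the relation $z\in J^+(x)$ is closed. If $z\in J(x)$, then $z=\exp_xv$ for a causal vector $v$, where we count $0$ as causal. Finally, as inextendible causal geodesics leave every compact set, the causal vectors $v\in T_x\M$ with $x$ and $\exp_xv$ in a given compact set form a compact set.

\subsection{The squared distance}
In this section $\Omega$ is a simple domain and $x_0\in\Omega$. We define the compact sets
\[
\mathcal L=\{sv:\ 0\le s\le1,\ v\in T_{x_0}\M\text{ future null or zero},\ \exp_{x_0}v\in\Omega\},\qquad L=\exp_{x_0}\mathcal L.
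\]

\begin{lem}\label{sigma}
There are relatively compact open neighborhoods $V$ of $x_0$ and $O$ of $L$, and a smooth map $v(x,z)\in T_x\M$ defined near $\overline V\times\overline O$, such that $\exp_xv(x,z)=z$, $v(x,x)=0$ and $v(x_0,L)=\mathcal L$. The function $\sigma_x(z)=g(v(x,z),v(x,z))$ satisfies
\begin{equation}\label{sign}
\sigma_x(z)\le0\iff z\in J(x),\qquad (x,z)\in\overline V\times\overline O.
\end{equation}
\end{lem}

\begin{proof}
By simplicity, the map $(x,v)\mapsto(x,\exp_xv)$ is injective on $\mathcal L$ and has invertible differential there. It is therefore a diffeomorphism on an open neighborhood $\mathcal N$ of $\mathcal L$ in $T\M$, and its inverse defines $v$. Clearly $\sigma_x(z)\le0$ implies $z\in J(x)$.

If the converse failed for all small $V$ and $O$, there would be causal vectors $v_k\in T_{x_k}\M\setminus\mathcal N$ with $x_k\to x_0$ and $\exp_{x_k}v_k\to z\in L$. A subsequence converges to a causal vector $v\notin\mathcal L$ with $\exp_{x_0}v=z$. This contradicts the uniqueness of the causal curve from $x_0$ to $z$.
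\end{proof}

Since $\sigma_x$ depends smoothly on $x$, it follows from \eqref{sign} that
\begin{equation}\label{lip}
\sigma_x\le C\operatorname{dist}(x,\tilde x)\quad\text{on }O\cap J(\tilde x),\qquad x,\tilde x\in\overline V.
\end{equation}

\subsection{Pseudoconvex hypersurfaces}
We set $\tau_x(z)=dt(v(x,z))$. This function is linear in the normal coordinates centered at $x$.

\begin{lem}\label{pc}
After shrinking $V$ and $O$, there are $\lambda_0>0$ and $\Phi\in C^\infty(\R)$ with the following properties for $x\in V$ and $0<\lambda\le\lambda_0$. We have $\Phi(\tau_x)\ge1/2$ on $O$, and at every zero in $O$ of the function $\psi=\sigma_x-\lambda\Phi(\tau_x)$,
\begin{equation}\label{pcc}
g(\nabla\psi,\nabla\psi)>0,\qquad \Hess\psi(N,N)>0\quad\text{for all null $N\ne0$ with }N\psi=0.
\end{equation}
\end{lem}

\begin{proof}
We drop the subscript $x$. Let $X$ be the radial vector field of the normal coordinates $v(x,\cdot)$. By the Gauss lemma,
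\[
\nabla\sigma=2X,\qquad g(X,X)=\sigma,\qquad \nabla_XX=X,\qquad X\tau=\tau.
\]
Hence $\Hess\tau(X,X)=0$, and the tensor $H=\Hess\sigma-2g$ satisfies $H(X,\cdot)=0$. The Christoffel symbols vanish at $x$. Therefore $\Hess\tau=0$ at $x$, and $|H|\le C|X|^2$ on $O$, uniformly in $x$.

Let $\mathcal K$ be the compact set of triples $(x_0,z,N)$ where $z\in L$ and $N$ is a null vector at $z$ with $|N|=1$ and $g(X,N)=0$. For such a triple, either $z=x_0$, or $X$ is a nonzero null vector parallel to $N$ and $\tau>0$. In both cases
\begin{equation}\label{onK}
N\tau\ne0,\qquad \Hess\tau(N,N)=0.
\end{equation}
Fix a compact neighborhood $\mathcal K'$ of $\mathcal K$, among the triples $(x,z,N)$ with $N$ null and $|N|=1$, on which $N\tau\neq0$. On $\mathcal K'$ we rescale $N$ so that $N\tau=1$, and we set $Y=X-\tau N$. Then
\[
Y\tau=0,\qquad g(Y,Y)=\sigma-\tau N\sigma,\qquad 2g(Y,N)=N\sigma.
\]
The metric $g$ is positive definite on $N^\perp\cap\ker d\tau$, because this subspace of $N^\perp$ does not contain $N$. By compactness,
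\[
|Y|^2\le C\big(|g(Y,Y)|+g(Y,N)^2\big).
\]
From $H(X,\cdot)=0$ we get $\tau^2H(N,N)=H(Y,Y)$. Consequently
\[
(\tau^2+|Y|^2)|H(N,N)|\le C|X|^2|Y|^2\le C(\tau^2+|Y|^2)|Y|^2 .
\]
As $H=0$ where $X=0$, we conclude that there is $C_0$ such that, on $\mathcal K'$,
\begin{equation}\label{key}
|\Hess\sigma(N,N)|\le C_0\big(|\sigma-\tau N\sigma|+(N\sigma)^2\big).
\end{equation}

Let $C_1=C_0+1$ and $\Theta(s)=e^{C_1s^2/2}$. We define $\Phi$ by $\Phi''=-C_1\Theta$ and $\Phi(0)=1$, with $\Phi'(0)$ so large that $\Phi\ge1$ on the compact set $\tau_{x_0}(L)\subset[0,\infty)$. Whatever the value of $\Phi'(0)$, differentiation shows that
\[
\Phi(s)-s\Phi'(s)=\Theta(s)\ge1.
\]

If $|N|=1$ and $N\psi=0$, then $g(X,N)=O(\lambda)$. Thus, for small $V$, $O$ and $\lambda_0$, the triples occurring in \eqref{pcc} are as close to $\mathcal K$ as we wish. By \eqref{onK} we may assume that they lie in $\mathcal K'$ and that, with the normalization $N\tau=1$,
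\[
|\Phi'\Hess\tau(N,N)|\le1/4,\qquad C_0\lambda(\Phi')^2\le1/4.
\]
We may also assume that $\Phi(\tau)\ge1/2$ on $O$. If $\psi=N\psi=0$, then $N\sigma=\lambda\Phi'$ and $\sigma-\tau N\sigma=\lambda\Theta$. Now \eqref{key} gives
\[
\Hess\psi(N,N)=\Hess\sigma(N,N)+\lambda C_1\Theta-\lambda\Phi'\Hess\tau(N,N)\ge\lambda(\Theta-1/2)>0.
\]
Finally, where $\psi=0$ we have
\[
g(\nabla\psi,\nabla\psi)=4\sigma-4\lambda\tau\Phi'+O(\lambda^2)=4\lambda\Theta+O(\lambda^2),
\]
which is positive if $\lambda_0$ is small.
\end{proof}

\subsection{The continuation result}
We call $w$ an \emph{admissible wave} on an open set if one of the following holds there:
\begin{enumerate}
\item[(a)] $w$ is a distribution and $Pw=0$, for some $P$ of the form \eqref{P} with smooth coefficients;
\item[(b)] $w\in H^{1/2}_{loc}\cap L^p_{loc}$ and $(\Box_g+q)w=0$, for some $q\in L^{(n+1)/2}_{loc}$.
\end{enumerate}
We use the following known result.

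\begin{thm}[H\"ormander; Koch and Tataru]\label{ucp}
Let $\psi$ be smooth near $z$, and suppose that $\psi(z)=0$ and that \eqref{pcc} holds at $z$. An admissible wave that vanishes on $\{\psi>0\}$ near $z$ vanishes in a neighborhood of $z$.
\end{thm}

Indeed, for a real second order symbol, \eqref{pcc} is strong pseudoconvexity of a non-characteristic surface. In case (a), every null geodesic through $z$ enters $\{\psi>0\}$ arbitrarily close to $z$. So $w$ is smooth near $z$ by propagation of singularities, and \cite[Theorem 28.3.4]{H} applies. Case (b) is the unique continuation theorem for the wave equation in \cite{KT}, where the Carleman estimate bounds a weighted $L^p\cap H^{1/2}$ norm of $w$ by a weighted $L^{p'}+H^{-1/2}$ norm of $\Box_gw$. See also \cite{DSF}.

For $x\in V$ and $\eps>0$ we write $O_\eps(x)=\{z\in O:\sigma_x(z)>\eps\}$.

\begin{prop}\label{cone}
After shrinking $V$, there is $C\ge1$ such that the following holds for all $x\in V$ and $\eps>0$. If $w$ is an admissible wave on $O_\eps(x)$ with support in $\Omega\cap J^+(\overline V)$, then $w=0$ on $O_{C\eps}(x)$.
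\end{prop}

\begin{proof}
Fix an open neighborhood $O'\Subset O$ of $L$. If $V\subset O'$ is small enough, then
\begin{equation}\label{thin}
\Omega\cap J^+(\overline V)\subset O'\cup I^+(x),\qquad x\in V.
\end{equation}
Otherwise, passing to the limit as $V$ shrinks, we would find a point of $\Omega\cap J^+(x_0)$ outside $O'\cup I^+(x_0)$. But a point of $\Omega\cap J^+(x_0)$ outside $I^+(x_0)$ lies in $L$. By \eqref{lip} we may also assume that $\sigma_x\le\lambda_0/2$ on $O\cap J^+(\overline V)$.

Let $E$ be the support of $w$ in $O_\eps(x)$, which we may suppose nonempty. By \eqref{sign} and \eqref{thin} we have $E\subset O'$. Moreover,
\[
\lambda:=\sup_E\frac{\sigma_x}{\Phi(\tau_x)}\le\lambda_0 .
\]
Suppose that $\lambda>2\eps$. A maximizing sequence accumulates at a point $z\in O$ with $\sigma_x(z)=\lambda\Phi(\tau_x(z))>\eps$, so $z\in E$. On the other hand, $w$ vanishes where $\sigma_x-\lambda\Phi(\tau_x)>0$. Lemma \ref{pc} and Theorem \ref{ucp} give $z\notin E$, a contradiction. Hence $\sigma_x\le2\eps\,\Phi(\tau_x)\le C\eps$ on $E$.
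\end{proof}

\section{Proof of Theorem \ref{t3}}

\subsection{The direct problem}
We write $\M=\R\times\Sigma$ with first coordinate $t$, and we set $u[s]=(u,\p_tu)|_{t=s}$ and $\mathcal H=H^{1/2}\times H^{-1/2}$. Let $I$ be a bounded interval and $s\in I$. For functions supported in $J(K)$, where $K$ is a fixed compact set, we have the Strichartz estimate \cite{MSS,Ta}
\begin{equation}\label{str}
\|u\|_{L^p(I\times\Sigma)}+\sup_{t\in I}\|u[t]\|_{\mathcal H}\le C\big(\|u[s]\|_{\mathcal H}+\|(\Box_g+q)u\|_{L^{p'}(I\times\Sigma)}\big)
\end{equation}
with $q=0$.

For compactly supported $q\in L^{(n+1)/2}$, divide $I$ into finitely many intervals on which the norm of $q$ is small, and sum a Neumann series on each. This shows that the Cauchy problem for $\Box_g+q$, with compactly supported data in $\mathcal H$ and source in $L^{p'}$, has a unique solution in $L^p_{loc}$. It satisfies \eqref{str} and has finite speed of propagation. The bound on $u[t]$ also controls $u$ in $H^{1/2}_{loc}(\M)$.

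\subsection{Locality and uniqueness}
We extend $q_1$ and $q_2$ by zero and set $f=q_2-q_1$. Let $u\in L^p_{loc}(\M)$ solve $(\Box_g+q_2)u=0$. Since $\mathcal C_{q_1}=\mathcal C_{q_2}$, there is $u_1\in L^p(\Omega)$ with $(\Box_g+q_1)(1_\Omega u_1)=(\Box_g+q_2)(1_\Omega u)$. Then $w=1_\Omega(u_1-u)$ satisfies
\begin{equation}\label{w}
(\Box_g+q_1)w=fu\ \text{ on }\M,\qquad \supp w\subset\Omega.
\end{equation}
In particular $w$ is the retarded solution of this equation, and it depends linearly on $u$.

Suppose that $f\ne0$, and let $x_0$ minimize $t$ on $\supp f$. We may assume that $x_0=(0,0)$ in local coordinates $(t,x')$, and we write $B_\rho=\{|x'|<\rho\}$. Let $V$ be given by Proposition \ref{cone}. We choose a small $\rho>0$ and then $s_0>0$ such that $[0,s_0]\times B_{4\rho}\subset V$, and such that causal curves meeting this set move by less than $\rho/4$ in $x'$ while $0\le t\le s_0$.

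Fix $s\in(0,s_0)$. For $\varphi\in C_0^\infty(B_{2\rho})^2$, let $u$ be the solution of $(\Box_g+q_2)u=0$ with $u[s]=\varphi$, and set $\mathcal A\varphi=w|_{t=s}$. As $f=0$ for $t<0$, finite speed of propagation gives
\[
\supp w\subset\Omega\cap J^+(\overline V),\qquad \supp\mathcal A\varphi\subset B_{3\rho}.
\]

We first show that $\mathcal A$ is local. Let $\varphi$ be supported within distance $\eps$ of $x'\in B_{2\rho}$, and put $x=(s,x')$. By \eqref{lip}, $u=0$ on $O_{C\eps}(x)$, so $w$ is an admissible wave there. By Proposition \ref{cone}, $w=0$ on $O_{C'\eps}(x)$. The slice $\{t=s\}$ is spacelike, so $\sigma_x(s,z')\ge|z'-x'|^2/C$ for $z'\in B_{4\rho}$. Hence $\mathcal A\varphi$ is supported within distance $C\sqrt\eps$ of $x'$. Using finer and finer partitions of unity, we obtain $\supp\mathcal A\varphi\subset\supp\varphi$ for every $\varphi$. By \cite[Theorem 5.2.3]{H}, $\mathcal A$ is a differential operator with distribution coefficients, locally of finite order.

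It follows that, for $\chi\in C_0^\infty(B_{2\rho})$, the function
\[
m(\mu)=\big\langle\mathcal A(e^{i\mu x^1}\varphi),e^{-i\mu x^1}\chi\big\rangle
\]
is a polynomial in $\mu$. Let $u_\mu$ be the solution with $u_\mu[s]=\mu^{-1/2}e^{i\mu x^1}\varphi$. We have $\|e^{-i\mu x^1}\chi\|_{H^{-1/2}}\le C\mu^{-1/2}$ for $\mu\geq1$, so \eqref{str} and \eqref{w} give
\[
|m(\mu)|\le C\|fu_\mu\|_{L^{p'}}.
\]
As $\mu\to\infty$, the data $u_\mu[s]$ are bounded and tend weakly to zero in $\mathcal H$. Thus $u_\mu$ is bounded in $L^p(\Omega)$, and it tends to zero in $L^2(\Omega)$ by Rellich's theorem. Approximating $f$ in $L^{(n+1)/2}$ by bounded functions, we see that $\|fu_\mu\|_{L^{p'}}\to0$. The polynomial $m$ is therefore zero, and its value at $\mu=0$ gives $\mathcal A\varphi=0$. By density, $w|_{t=s}=0$ whenever $u[s]\in\mathcal H$ has compact support in $B_{2\rho}$.

Now fix $\varphi_0\in C_0^\infty(B_\rho)$ equal to $1$ on $B_{\rho/2}$. For rational $r\in(0,s_0)$, let $u^r$ be the solution with $u^r[r]=(\varphi_0,0)$. Its data at every time $s\in(0,s_0)$ have compact support in $B_{2\rho}$. The corresponding $w$ thus vanishes for $0<t<s_0$, and so does $fu^r$ by \eqref{w}. Hence, for almost every $s\in(0,s_0)$, we have $f(s,\cdot)u^r(s,\cdot)=0$ for all rational $r\in(0,s_0)$. Interpolating between $H^{1/2}$ and $H^{-1/2}$ in \eqref{str}, we get
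\[
\|u^r(s,\cdot)-\varphi_0\|_{L^2}\le C|s-r|^{1/2}.
\]
Letting $r\to s$, we find $f(s,\cdot)=0$ on $B_{\rho/2}$. So $f$ vanishes near $x_0$, which is a contradiction. \qed

\section{Light rays and causality}

In Sections 4--6 we work under the hypotheses of Theorem \ref{t2}. We extend $P_j$ smoothly to the spacetime $\M_j$ containing $\Omega_j$. For the Cauchy problem and the advanced and retarded solution operators on $\M_j$ we refer to \cite{BGP}.

If $P_1u=0$, we let $\T u$ be the solution for $P_2$ with the same Cauchy data on $\Sigma_-$. The map $\T$ is a continuous bijection, both on smooth and on distributional solutions. By hypothesis and density, $u$ and $\T u$ also have the same Cauchy data on $\Sigma_+$.

In this section we consider covectors up to positive factors. For $\xi\in T^*\Sigma_-\setminus0$, let $\beta_j^\pm(\xi)$ be the null bicharacteristic of $g_j$ through the covector $\zeta$ that restricts to $\xi$ and satisfies $\zeta(\nu)=\pm|\xi|_{g_j}$. The sign is $+$ when the vector dual to $\zeta$ is future directed.

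We recall some facts on the strictly hyperbolic Cauchy problem, see \cite[Sections 23.2 and 26.1]{H}. The wave front set of a solution is a union of null bicharacteristics. Their restrictions to a spacelike Cauchy surface form the wave front set of the pair of Cauchy data. Moreover, the factorization of $P_j$ gives classical pseudodifferential operators $\Lambda_j^\pm$ on $\Sigma_-$, with principal symbols $\pm i|\xi|_{g_j}$, such that for solutions of $P_ju=0$,
\begin{equation}\label{fac}
\beta_j^\pm(\xi)\subset\WF(u)\iff\xi\in\WF\big(\p_\nu u|_{\Sigma_-}-\Lambda_j^\mp(u|_{\Sigma_-})\big).
\end{equation}

\begin{lem}\label{rays}
For each $\xi$ and each sign, $\beta_1^\pm(\xi)$ and $\beta_2^\pm(\xi)$ restrict to the same element of $T^*\Sigma_+$. If $P_1u=0$, then $\beta_1^\pm(\xi)\subset\WF(u)$ if and only if $\beta_2^\pm(\xi)\subset\WF(\T u)$.
\end{lem}

\begin{proof}
Let $v$ be a distribution on $\Sigma_-$ whose wave front set is the ray through $\xi$. Let $u^\pm$ be the solutions for $P_1$ with data $(v,\Lambda_1^\pm v)$. By \eqref{fac}, $\WF(u^\pm)=\beta_1^\pm(\xi)$.

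The data on $\Sigma_-$ show that each of the sets $\WF(\T u^\pm)$ consists of one or both of $\beta_2^+(\xi)$ and $\beta_2^-(\xi)$. The data on $\Sigma_+$ show that each bicharacteristic in $\WF(\T u^\pm)$ has the same restriction to $\Sigma_+$ as $\beta_1^\pm(\xi)$. By simplicity, $\beta_1^+(\xi)$ and $\beta_1^-(\xi)$ reach $\Sigma_+$ at different points. Hence the two sets $\WF(\T u^\pm)$ are disjoint, and each is a single bicharacteristic.

As $\Lambda_1^+-\Lambda_2^-$ is elliptic, \eqref{fac} gives $\beta_2^+(\xi)\subset\WF(\T u^+)$. Thus $\WF(\T u^\pm)=\beta_2^\pm(\xi)$, which proves the first claim. By \eqref{fac} again, $(\Lambda_1^\pm-\Lambda_2^\pm)v$ is smooth for every such $v$. A classical operator that is not smoothing is elliptic of some order at some covector. So $\Lambda_1^\pm-\Lambda_2^\pm$ is smoothing, and the second claim follows from \eqref{fac}.
\end{proof}

We say that $\beta_1^\pm(\xi)$ and $\beta_2^\pm(\xi)$ are \emph{matched}, and we use the same word for the underlying null geodesics.

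\begin{lem}\label{caus}
For every $a\in\Sigma_-$ we have $J_2^+(a)\cap\Sigma_+=J_1^+(a)\cap\Sigma_+\ne\Sigma_+$. Two distinct null geodesics through an interior point of $\Omega_2$ do not meet again in $\Omega_2$.
\end{lem}

\begin{proof}
Let $R_j\subset\Sigma_-\times\Sigma_+$ be the closed set of pairs that are causally related for $g_j$. Let $Z$ be the set of pairs joined by a null geodesic. By Lemma \ref{rays}, it is the same for both metrics. The set $R_j\setminus Z$ consists of chronologically related pairs, so it is open. It is therefore a union of components of the complement of $Z$.

By simplicity and Lemma \ref{sigma} applied to $\Omega_1$, $Z$ is locally the regular zero set of $\sigma_a(b)$, and $R_1$ is locally given by $\sigma_a(b)\le0$. In particular $Z=\p R_1$ and $J_1^+(a)\not\supset\Sigma_+$. Since $n\ge2$, the compact hypersurface $Z$ is connected. Its complement thus has exactly two components, namely $R_1\setminus Z$ and the complement of $R_1$.

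Let $\gamma_1,\gamma_2$ be matched future directed null geodesics from $a$ to $b$. By Lemma \ref{rays} there is $\eta\in T_b\Sigma_+$ with $g_j(\dot\gamma_j,\eta)<0$ for both $j$. By the Gauss lemma, moving $b$ slightly in the direction $\eta$ gives a point of $I_1^+(a)\cap I_2^+(a)$. So $R_2$ contains the first component. By \eqref{hor} it does not contain both, and hence $R_2=R_1$.

Consequently $Z=\p R_2$, and the endpoints of a null geodesic crossing $\Omega_2$ are not chronologically related. Suppose that two distinct null geodesics meet at an interior point and at another point of $\Omega_2$. Replacing a segment of the first by a segment of the second gives a causal curve with a corner. The endpoints of the first geodesic are then chronologically related, which is impossible.
\end{proof}

\begin{lem}\label{sep}
Let $z,\tilde z\in\Omega_j$, and if $j=2$ assume that $z$ is an interior point. If there is a constant $c$ such that $u(z)=cu(\tilde z)$ for all smooth solutions of $P_ju=0$, then $z=\tilde z$.
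\end{lem}

\begin{proof}
Let $G$ be the difference of the retarded and advanced solution operators of the transpose $P_j^t$. By duality the hypothesis gives $G\delta_z=cG\delta_{\tilde z}$. The wave front set of $G\delta_z$ is the union of all null bicharacteristics through $z$, and likewise for $\tilde z$. So every null geodesic through $z$ passes through $\tilde z$. If $z\ne\tilde z$, this contradicts simplicity for $j=1$ and Lemma \ref{caus} for $j=2$.
\end{proof}

\section{Focusing of light rays}

The goal of this section is the following local result.

\begin{prop}\label{loc}
Let $x_0\in\Omega_1\setminus\Sigma_+$ and $y_0\in\Omega_2\setminus\Sigma_+$. Identify neighborhoods of these points by coordinates $z=(z^0,z')$ centered at them, and let $D=\{z^0=0\}$. Suppose that near $0$:
\begin{enumerate}
\item[(i)] for both metrics $D$ is spacelike, and $\{z^0\ge0\}$ is its future side and lies in $\Omega_j$;
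\item[(ii)] there is a smooth nowhere vanishing function $c$ such that $\T u$ and $cu$ have the same Cauchy data on $D$, for every smooth solution of $P_1u=0$.
\end{enumerate}
Then for each $y$ close to $0$ with $y^0\ge0$, there are $x\in\Omega_1$ and a constant $c_y$ such that $\T u(y)=c_yu(x)$ for every such $u$.
\end{prop}

We take the coordinate neighborhoods inside small causally convex sets. We use the notation of Section 2 for $\Omega_1$ and $x_0$. By density, (ii) extends to distributional solutions. Applying it to solutions singular along a single bicharacteristic, and using Lemma \ref{rays}, we see that matched bicharacteristics cross $D$ near $0$ at the same point and with the same tangential covector.

\subsection{Geometric optics solutions}
For $\xi\in\R^n\setminus0$, let $\phi_j(z,\xi)$ be the solution near $0$ of
\[
g_j(\nabla\phi_j,\nabla\phi_j)=0,\qquad\phi_j|_D=z'\cdot\xi,\qquad\nabla\phi_j\text{ future directed}.
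\]
It is homogeneous of degree one in $\xi$. Differentiating the equation in $\xi$ shows that $\p_\xi\phi_j$ is constant along the rays of $\phi_j$. Hence the ray through $z$ crosses $D$ at the point $\p_\xi\phi_j(z,\xi)$.

For $|\omega|=1$ and $\mu\ge1$, the usual transport equations give solutions $u_\mu$ of $P_1u_\mu=0$ on $\M_1$, with compactly supported Cauchy data on $D$, such that
\begin{equation}\label{go1}
u_\mu\sim e^{i\mu\phi_1(z,\omega)}\sum_{k\ge0}\mu^{-k}a_k(z,\omega),\qquad a_0(0,\omega)=1 .
\end{equation}
Here and below, expansions hold near $0$ with all derivatives in $z$, uniformly in $\omega$. We claim that
\begin{equation}\label{go2}
\T u_\mu\sim e^{i\mu\phi_2(z,\omega)}\sum_{k\ge0}\mu^{-k}b_k(z,\omega),\qquad b_0(0,\omega)=c(0).
\end{equation}

By (ii), $\T u_\mu$ is the sum of an expansion with phase $\phi_2$ and of a second one. The second phase $\tilde\phi_2$ has the same values on $D$ and a past directed gradient. Suppose that the second expansion is not zero, and let $z$ be a point where its leading amplitude does not vanish. Put $s=\tilde\phi_2(z,\omega)$ and $U=\int_1^\infty e^{-i\mu s}u_\mu\,d\mu$. Then $\WF(U)$ contains only bicharacteristics of sign $+$, while $\WF(\T U)$ contains $d\tilde\phi_2(z,\omega)$, which has sign $-$. This contradicts Lemma \ref{rays}, and \eqref{go2} follows.

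\subsection{Approximate locality}
Given $y$ near $0$ with $y^0\ge0$, we choose $x$ in a fixed small closed ball about $0$ so as to minimize
\[
\delta_0=\max_{|\omega|=1}|h(\omega)|,\qquad h(\xi)=\phi_2(y,\xi)-\phi_1(x,\xi).
\]
The covectors $d\phi_1(0,\omega)$ span the cotangent space, so $\max_\omega|\phi_1(x,\omega)|\ge|x|/C$. Hence $\delta_0\to0$ and $x\to0$ as $y\to0$. In what follows $y$ is sufficiently close to $0$, and $\delta$ is any sufficiently small positive number with $\delta\ge\delta_0$. All constants are independent of $y$ and $\delta$.

We can write $\phi_j(z,\omega)+\phi_j(z,-\omega)=-z^0m_j(z,\omega)$ with $m_j$ smooth and positive. Then $x^0m_1(x,\omega)=y^0m_2(y,\omega)+h(\omega)+h(-\omega)$, and therefore
\begin{equation}\label{x0}
x^0\ge-C\delta_0 .
\end{equation}

\begin{lem}\label{approx}
If a smooth solution of $P_1u=0$ vanishes on the ball $B(x,C\delta^{1/4})$, then $\T u(y)=0$.
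\end{lem}

\begin{proof}
The second derivatives of $h$ are bounded near the unit sphere. By interpolation, $|\p_\xi h(\omega)|\le C\delta^{1/2}$. Each null geodesic of $g_2$ through $y$ is a ray of some $\phi_2(\cdot,\omega)$. The matched geodesic is the ray of $\phi_1(\cdot,\omega)$ crossing $D$ at $\p_\xi\phi_2(y,\omega)$. Up to $\Sigma_+$, it stays within $C\delta^{1/2}$ of the ray of $\phi_1(\cdot,\omega)$ through $x$. Hence the points where it crosses $D$ and $\Sigma_+$ lie in $O$ and satisfy $|\sigma_x|\le\eps$, with $\eps=C\delta^{1/2}$.

Let $K_-=J_2^-(y)\cap D$ and $K_+=J_2^+(y)\cap\Sigma_+$, regarded as subsets of $\Omega_1$. Their boundaries in $D$ and $\Sigma_+$ consist of such crossing points. We claim that
\begin{equation}\label{K}
(K_-\cup K_+)\cap O_\eps(x)=\emptyset .
\end{equation}
For $K_-$ this holds because $\sigma_x|_D$ is a convex function of $z'$ near $0$.

For $K_+$, observe that $\sigma_x|_{\Sigma_+}$ is a defining function of an embedded sphere bounding $J_1^+(x)\cap\Sigma_+$. As this sphere is connected, so is its outside $\Sigma_+\setminus J_1^+(x)$. Removing the collar $\{0<\sigma_x\le\eps\}$ leaves a connected set $E_+$, which contains $O_\eps(x)\cap\Sigma_+$ and does not meet $\p K_+$. Now take matched null geodesics through $x_0$ and $y_0$, starting from $a\in\Sigma_-$. By Lemma \ref{caus} there is $b\in\Sigma_+$ outside $J_1^+(a)\cup J_2^+(a)$, hence outside $J_1^+(x_0)\cup J_2^+(y_0)$. For $y$ and $\delta$ small we have $b\in E_+\setminus K_+$. Thus $E_+\cap K_+=\emptyset$, and \eqref{K} is proved.

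The value $\T u(y)$ is determined by the Cauchy data of $\T u$ near $K_-$, and also by its Cauchy data near $K_+$. Both are given by the Cauchy data of $u$. So there are distributions $F_\pm$ on $\M_1$, supported in $K_\pm$, such that
\[
\T u(y)=\langle F_-,u\rangle=\langle F_+,u\rangle\qquad\text{whenever }P_1u=0.
\]
Since $F_--F_+$ annihilates all solutions, the retarded and advanced solutions of $P_1^tw=F_--F_+$ coincide. It follows that
\[
\supp w\subset\big(\Omega_1\cap J_1^+(K_-)\big)\cup K_+.
\]
By \eqref{K} and Proposition \ref{cone}, $w=0$ on $O_{C\eps}(x)$.

Let $s=\max(x^0,0)$. Choose a smooth function $\chi(z^0)$ equal to $1$ for $z^0\le s+\delta$ and to $0$ for $z^0\ge s+2\delta$. The distribution $\chi w$ has compact support in the coordinate neighborhood, and we extend it by zero. Then
\[
\T u(y)=\langle F_--P_1^t(\chi w),u\rangle=-\langle[P_1^t,\chi]w,u\rangle .
\]
On the support of $[P_1^t,\chi]w$ we have $\sigma_x\le C\delta^{1/2}$, and $|z^0-x^0|\le C\delta$ by \eqref{x0}. Since $D$ is spacelike, $\sigma_x(z)\ge|z'-x'|^2/C-C|z^0-x^0|^2$ near $0$. Hence this support lies in $B(x,C\delta^{1/4})$.
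\end{proof}

\subsection{Proof of Proposition \ref{loc}}
We regard $u\mapsto\T u(y)$ as a distribution acting on the Cauchy data of $u$ on $\{z^0=x^0\}$. By (ii) and the energy estimates for $P_1$ and $P_2$, it is bounded by $C$ times the $C^m$ norm of these data, for a fixed integer $m$. By Lemma \ref{approx} and finite speed of propagation, it is supported within distance $C\delta^{1/4}$ of $x$.

Fix $N=2m+17$. We replace the two Cauchy data by their Taylor polynomials of degree $N-1$ at $x$, and we cut off the remainders at scale $\delta^{1/4}$. This gives
\begin{equation}\label{taylor}
\T u(y)=\sum_{k=0}^NQ_k(\p)u(x)+O\big(\delta^{(N-m)/4}\|u\|_{C^{N+1}}\big),
\end{equation}
where the norm is taken in a fixed neighborhood of $0$. Here $Q_k(\zeta)$ is a homogeneous polynomial of degree $k$ and of degree at most one in $\zeta_0$. Its coefficients are bounded and do not depend on $\delta$.

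A polynomial of this type that vanishes on one half of the null cone vanishes on all of it. It then has two roots in $\zeta_0$ for each $\zeta'\ne0$, so it is zero. By compactness, its coefficients satisfy
\begin{equation}\label{inj}
|Q_k|\le C\max_{|\omega|=1}|Q_k(d\phi_1(x,\omega))|.
\end{equation}

We apply \eqref{taylor} to $u_\mu$ with $\delta^{-1/8}\le\mu\le2\delta^{-1/8}$, and we multiply by $e^{-i\mu\phi_1(x,\omega)}$. The remainder is $O(\delta^{(N-2m-1)/8})=O(\delta^2)$. We truncate \eqref{go1} and \eqref{go2} at a fixed order, so high that the resulting errors are $O(\mu^{-16})=O(\delta^2)$. On the left side we also replace $e^{i\mu h}$ by $1+i\mu h-\mu^2h^2/2$, with error $O(\mu^3\delta^3)=O(\delta^2)$.

The left and right sides are now Laurent polynomials $\sum\ell_k\mu^k$ and $\sum r_k\mu^k$, with exponents in a fixed finite range. Writing $a_0=a_0(x,\omega)$ and $b_0=b_0(y,\omega)$, we have
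\begin{gather*}
\ell_0=b_0+O(\delta),\qquad \ell_1=ihb_0+O(\delta^2),\qquad \ell_k=O(\delta^2)\quad(k\ge2),\\
r_k=a_0Q_k\big(i\,d\phi_1(x,\omega)\big)+O\Big(\sum_{l>k}|Q_l|\Big)\quad(0\le k\le N).
\end{gather*}
The two polynomials differ by $O(\delta^2)$ on $[\delta^{-1/8},2\delta^{-1/8}]$. Rescaling this interval to $[1,2]$ and using the equivalence of norms in finite dimension, we obtain $|\ell_k-r_k|\le C\delta^2$ for $k\ge0$.

Both $a_0$ and $b_0$ are bounded away from zero. By \eqref{inj} and downward induction, $Q_k=O(\delta^2)$ for $k\ge2$. The case $k=1$ then gives
\[
a_0Q_1(d\phi_1(x,\omega))=hb_0+O(\delta^2),
\]
so that $Q_1=O(\delta)$. The case $k=0$ gives $a_0Q_0=b_0+O(\delta)$. Hence $|Q_0|\ge1/C$ and
\[
h(\omega)=Q_0^{-1}Q_1(d\phi_1(x,\omega))+O(\delta^2).
\]
Taking real parts, we find a real vector $\eta=O(\delta)$, independent of $\omega$, with $h(\omega)=d\phi_1(x,\omega)\eta+O(\delta^2)$. Therefore
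\[
\max_{|\omega|=1}|\phi_2(y,\omega)-\phi_1(x+\eta,\omega)|\le C\delta^2 ,
\]
and the minimality of $x$ yields $\delta_0\le C\delta^2$.

If $\delta_0>0$ we may take $\delta=\delta_0$, which is a contradiction for $y$ close to $0$. Thus $\delta_0=0$, and $x\in\Omega_1$ by \eqref{x0}. We can now let $\delta\to0$. This shows that $Q_k=0$ for $k\ge1$, and \eqref{taylor} becomes $\T u(y)=Q_0u(x)$. \qed

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

\subsection{Proof of Theorem \ref{t2}}
Let $\mathcal R$ be the set of $y\in\Omega_2$ for which there are $\Psi(y)\in\Omega_1$ and $c(y)\in\mathbb C$ such that
\begin{equation}\label{ev}
\T u(y)=c(y)\,u(\Psi(y))\qquad\text{for all smooth solutions of }P_1u=0.
\end{equation}
We have $c(y)\ne0$ because $\T$ is onto. By Lemma \ref{sep}, $\Psi(y)$ and $c(y)$ are unique. The set $\mathcal R$ contains $\p\Omega_2$, where $\Psi$ is the identity and $c=1$. By Lemma \ref{sep} again, $\Psi$ is injective on $\mathcal R$. In particular, it sends interior points to interior points.

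Suppose that $y_k\in\mathcal R$ and $y_k\to y$. Along a subsequence, $\Psi(y_k)$ converges to some $x\in\Omega_1$. Testing \eqref{ev} with a solution that does not vanish at $x$, we see that $c(y_k)$ converges too. Hence $\mathcal R$ is closed, and by uniqueness $\Psi$ and $c$ are continuous on it.

Let $y_0\in\mathcal R$ and $x_0=\Psi(y_0)$. Fix a solution $u^*$ with $u^*(x_0)\ne0$. We choose solutions $u^0,\dots,u^n$ such that the functions
\begin{equation}\label{coord}
\operatorname{Re}(u^k/u^*)\quad\text{and}\quad\operatorname{Re}(\T u^k/\T u^*),\qquad 0\le k\le n,
\end{equation}
are coordinates near $x_0$ and near $y_0$, respectively. This is possible because the two Jacobians are real polynomials in $(u^0,\dots,u^n)$, and neither is identically zero, since the first order jet of a solution at a point is arbitrary. By \eqref{ev}, in these coordinates $\Psi$ is the identity on $\mathcal R$ near $y_0$, and $c$ agrees there with the smooth function $\T u^*/u^*$.

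We now show that $\mathcal R=\Omega_2$. Let $t_\pm$ be time functions on $\M_2$ as in Section 2, vanishing on $\Sigma_\pm$. The function $t=t_-/(t_--t_+)$ has timelike gradient on $\Omega_2$, and it equals $0$ on $\Sigma_-$ and $1$ on $\Sigma_+$. Suppose that $\mathcal R\ne\Omega_2$, and let $y_0$ minimize $t$ on the closure of $\Omega_2\setminus\mathcal R$. Then $t(y_0)<1$ and $\{t\le t(y_0)\}\subset\mathcal R$. We check the hypotheses of Proposition \ref{loc} at $y_0$ and $x_0=\Psi(y_0)$.

If $y_0\in\Sigma_-$, we use boundary normal coordinates for the two metrics, based on the same chart of $\Sigma_-$. Then (i) and (ii) hold with $c=1$.

If $y_0$ is an interior point, so is $x_0$. We use the coordinates \eqref{coord}, composed with a common diffeomorphism so that $z^0=t-t(y_0)$ on $\Omega_2$. For $z^0\le0$ we have $\T u=cu$ with $c=\T u^*/u^*$, which gives (ii). On $\{z^0<0\}$ this identity extends to distributional solutions. By Lemma \ref{rays}, the two metrics have the same time oriented null cones there. By continuity the same holds on $D$, which gives (i).

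In both cases Proposition \ref{loc} shows that $\mathcal R$ contains a neighborhood of $y_0$ in $\Omega_2$. This contradicts the choice of $y_0$, so $\mathcal R=\Omega_2$.

The coordinates \eqref{coord} now show that $\Psi$ and $c$ are smooth up to the boundary and that $d\Psi$ is invertible. The image of the interior of $\Omega_2$ is open and closed in the interior of $\Omega_1$. Hence $\Psi$ is a diffeomorphism.

The second order jets of solutions at a point $x$ fill the hyperplane $\{P_1u(x)=0\}$. Since $P_2(c\Psi^*u)=0$ for all solutions, there is a function $b$ with $P_2(c\Psi^*u)=b\Psi^*(P_1u)$ for all smooth $u$. Comparing principal symbols gives $\Psi^*g_1=\kappa g_2$ with $\kappa=b/c$, and $\kappa>0$ in view of the signature. This proves \eqref{gauge}. On the boundary, $c\Psi^*u$ and $u$ have the same normal derivative for all solutions $u$. Hence $\p_\nu c=0$ and $d\Psi$ maps the unit normal to the unit normal, so $\kappa=1$ there. \qed

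\subsection{Proof of Theorem \ref{t1}}
A simple slab satisfies \eqref{hor}, by Lemma \ref{sigma}. So Theorem \ref{t2} applies with $P_j=\Box_{g_j}$. As $\T1=1$, \eqref{ev} gives $c=1$. Then \eqref{gauge} reads
\[
\Box_{g_2}u=\kappa\Box_{\kappa g_2}u=\Box_{g_2}u-\frac{n-1}2\,g_2(\nabla\log\kappa,\nabla u),\qquad u\in C^\infty(\Omega_2).
\]
Since $n\ge2$, $\kappa$ is constant. It equals $1$ on the boundary, so $g_2=\Psi^*g_1$. \qed

\section{Proof of Proposition \ref{sharp}}

On $\R\times S^n$ with $n$ odd, let $P_0=\p_t^2-\Delta+(n-1)^2/4$ and $\alpha(t,x)=(t+\pi,-x)$. The spherical harmonics of degree $k$ have parity $(-1)^k$ and oscillate with the integer frequency $k+(n-1)/2$. Hence every solution of $P_0u=0$ satisfies
\begin{equation}\label{per}
u\circ\alpha=\theta u,\qquad\theta=(-1)^{(n-1)/2}.
\end{equation}

Let $T>\pi$. Let $P_1$ be a small smooth perturbation of $P_0$ of the form \eqref{P}, with $P_1-P_0$ compactly supported in $\{0<t<\min(1,T-\pi)\}$. Let $P_2$ be its push-forward by $\alpha$. A solution $u_1$ for $P_1$ agrees with a solution $u_-$ for $P_0$ before the perturbation, and with a solution $u_+$ after it. By \eqref{per}, the solution $u_2=\theta\,u_1\circ\alpha^{-1}$ for $P_2$ agrees with the same $u_-$ near $t=0$ and the same $u_+$ near $t=T$. Thus $P_1$ and $P_2$ have the same Cauchy data on $[0,T]\times S^n$.

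Perturbing the potential gives two distinct potentials with the same set $\mathcal C_q$. Indeed, if $u_1\in L^p$, then $u_2-u_1\in H^1\subset L^p$ by the energy estimate.

Next, perturb the metric so that its Weyl tensor is not identically zero. In the second slab, the causal past of each point with nonzero Weyl tensor contains $\Sigma_-$. In the first slab this holds for no such point. So there is no conformal diffeomorphism between the two slabs that fixes the boundary.

Finally, let $T<\pi$. By \eqref{per}, $P_0$ has the same Cauchy data on the simple slab $[0,T]\times S^n$ and on $[0,T+2\pi]\times S^n$. Only the first of these satisfies \eqref{hor}, so they are not conformally equivalent. \qed

\begin{thebibliography}{99}

\bibitem{AFO1} S. Alexakis, A. Feizmohammadi, L. Oksanen, \emph{Lorentzian Calder\'on problem under curvature bounds}, Invent. Math. 229 (2022), 87--138.

\bibitem{AFO2} S. Alexakis, A. Feizmohammadi, L. Oksanen, \emph{Lorentzian Calder\'on problem near the Minkowski geometry}, J. Eur. Math. Soc. 27 (2025).

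\bibitem{BGP} C. B\"ar, N. Ginoux, F. Pf\"affle, \emph{Wave equations on Lorentzian manifolds and quantization}, EMS, 2007.

\bibitem{BK} M. Belishev, Y. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992), 767--804.

\bibitem{BS} A. Bernal, M. S\'anchez, \emph{Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions}, Lett. Math. Phys. 77 (2006), 183--197.

\bibitem{CR} P. Caro, A. Ruiz, \emph{An inverse problem for data-driven prediction in quantum mechanics}, J. Math. Phys. 65 (2024).

\bibitem{CFKU} C. C\^arstea, A. Feizmohammadi, K. Krupchyk, G. Uhlmann, \emph{The anisotropic Calder\'on problem and its linearizations from local boundary measurements}, arXiv:2612.32591.

\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu, L. Tao, \emph{Global recovery of Lorentzian principal geometry from the hyperbolic Dirichlet-to-Neumann map}, arXiv:2608.29332.

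\bibitem{DSF} D. Dos Santos Ferreira, \emph{Sharp $L^p$ Carleman estimates and unique continuation}, Duke Math. J. 129 (2005), 503--550.

\bibitem{DKS} D. Dos Santos Ferreira, C. Kenig, M. Salo, \emph{Determining an unbounded potential from Cauchy data in admissible geometries}, Comm. Partial Differential Equations 38 (2013), 50--68.

\bibitem{E} G. Eskin, \emph{Inverse hyperbolic problems with time-dependent coefficients}, Comm. Partial Differential Equations 32 (2007), 1737--1758.

\bibitem{FIKO} A. Feizmohammadi, J. Ilmavirta, Y. Kian, L. Oksanen, \emph{Recovery of time-dependent coefficients from boundary data for hyperbolic equations}, J. Spectr. Theory 11 (2021), 1107--1143.

\bibitem{FIO} A. Feizmohammadi, J. Ilmavirta, L. Oksanen, \emph{The light ray transform in stationary and static Lorentzian geometries}, J. Geom. Anal. 31 (2021), 3656--3682.

\bibitem{FO} S. Filippas, L. Oksanen, \emph{Stability for a formally determined Lorentzian inverse problem}, arXiv:2610.10413.

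\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial differential operators I--IV}, Springer, 1983--1985.

\bibitem{HK} G. Hu, Y. Kian, \emph{Determination of singular time-dependent coefficients for wave equations from full and partial data}, Inverse Probl. Imaging 12 (2018), 745--772.

\bibitem{KO} Y. Kian, L. Oksanen, \emph{Recovery of time-dependent coefficient on Riemannian manifold for hyperbolic equations}, Int. Math. Res. Not. (2019), 5087--5126; arXiv:1606.07243.

\bibitem{KT} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005), 217--284.

\bibitem{LLS} M. Lassas, T. Liimatainen, M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. 377 (2020), 19--67.

\bibitem{MSS} G. Mockenhaupt, A. Seeger, C. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. 6 (1993), 65--130.

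\bibitem{ORS} L. Oksanen, Rakesh, M. Salo, \emph{Semiglobal uniqueness for the Lorentzian Calder\'on problem}, arXiv:2608.13116.

\bibitem{OS} L. Oksanen, M. Sarkkinen, \emph{Counterexamples to the Lorentzian Calder\'on problem}, arXiv:2604.20320.

\bibitem{ON} B. O'Neill, \emph{Semi-Riemannian geometry}, Academic Press, 1983.

\bibitem{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{S} P. Stefanov, \emph{Support theorems for the light ray transform on analytic Lorentzian manifolds}, Proc. Amer. Math. Soc. 145 (2017), 1259--1274.

\bibitem{SY} P. Stefanov, Y. Yang, \emph{The inverse problem for the Dirichlet-to-Neumann map on Lorentzian manifolds}, Anal. PDE 11 (2018), 1381--1414.

\bibitem{Ta} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients II}, Amer. J. Math. 123 (2001), 385--423.

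\end{thebibliography}

\end{document}
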